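\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\HH{{\mathbb H}}
\def\PP{{\mathbb P}}
\def\cO{{\mathcal O}}
\def\cR{{\mathcal R}}
\def\cJ{{\mathcal J}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Non-algebraic holomorphic Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Holomorphic Anosov flow, bending, arithmetic lattice}
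\subjclass[2020]{Primary: 37D20; secondary: 32M05, 22E40}

\begin{abstract}
\'E. Ghys classified holomorphic Anosov flows on compact complex threefolds. We show that the rigidity he found does not extend to higher dimensions. In complex dimension seven, and in every dimension $4r+3\geq 7$, we construct holomorphic Anosov flows on compact manifolds which, even up to finite covers, are not homotopy equivalent to any double coset space. These flows preserve a holomorphic volume form, but the H\"older exponents of their stable and unstable distributions are arbitrarily small.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A \textit{holomorphic Anosov flow} (\cite{ghys}) is a locally free holomorphic action $(\phi_T)$ of $\CC^*$ on a compact complex manifold $M$, preserving a continuous splitting
$$TM=E^{ss}\oplus T\cO\oplus E^{uu}$$
in which $T\cO$ is tangent to the orbits and, for some constants $C,\kappa>0$,
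$$\|D\phi_T|_{E^{ss}}\|\leq C|T|^{-\kappa},\qquad \|D\phi_{1/T}|_{E^{uu}}\|\leq C|T|^{-\kappa}\qquad (|T|\geq1).$$
The sums $E^s=E^{ss}\oplus T\cO$ and $E^u=E^{uu}\oplus T\cO$ are the \textit{weak} distributions.

In complex dimension three there are two basic examples:

-- \textit{the suspension} of a hyperbolic automorphism of a two-dimensional complex torus;

-- \textit{the diagonal flow} on a compact quotient $\Gamma\backslash\SL(2,\CC)$.

Ghys proved in \cite{ghys} that, up to finite covers, every holomorphic Anosov flow on a threefold is obtained from one of these by an explicit twisting. In particular, such a flow is rigid in two respects:

-- \textit{analytically:} its weak distributions are holomorphic;

-- \textit{topologically:} a finite index subgroup of $\pi_1(M)$ is a uniform lattice in a connected Lie group, as it is for an algebraic action.

Here an \textit{algebraic} action is an action by right translations on a double coset space $\Pi\backslash L/K$, where $L$ is a connected Lie group, $K$ a compact subgroup and $\Pi$ a uniform lattice acting freely on $L/K$ (\cite{tomter, BM}). Real Anosov flows on three-manifolds are far less rigid. Ghys's theorem leaves open whether holomorphy forces this rigidity in all dimensions: are the weak distributions of a holomorphic Anosov flow always holomorphic, and is the flow always orbit equivalent, up to finite covers, to an algebraic action? We answer both questions in the negative. To our knowledge, no non-algebraic example was known.

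We construct a uniform lattice $\Gamma\subset\SL(2,\CC)$ and a sequence $(M_m)_{m\geq1}$ of compact complex manifolds of dimension $7$. Each $M_m$ is a holomorphic bundle of complex tori over $\Gamma\backslash\SL(2,\CC)$.

\medskip
\noindent\textbf{Theorem \ref{th:flow}.}
\textit{For every $m\geq1$, the diagonal flow lifts to a holomorphic Anosov flow on $M_m$ which preserves a holomorphic volume form.}
\medskip

The invariant distributions of these flows are very far from being holomorphic:

\medskip
\noindent\textbf{Theorem \ref{th:rough}.}
\textit{Let $\alpha>0$. For $m$ large enough, none of the distributions $E^{ss}$, $E^{uu}$, $E^s$, $E^u$ is $\alpha$-H\"older on any non-empty open subset of $M_m$.}
\medskip

The underlying manifolds are not those of algebraic actions:

\medskip
\noindent\textbf{Theorem \ref{th:nonalg}.}
\textit{For $m$ large enough, no finite index subgroup of $\pi_1(M_m)$ is isomorphic to a uniform lattice in a connected Lie group. Hence no finite cover of $M_m$ is homotopy equivalent to a double coset space, and the flow is not orbit equivalent to an algebraic action, even up to finite covers. The groups $\pi_1(M_m)$ fall into infinitely many commensurability classes.}
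\medskip

The same statements hold in every dimension $4r+3\geq7$, and seven is the lowest dimension in which a flat torus bundle of this kind exists (\S~\ref{sub:dimensions}). We do not decide the question in the remaining dimensions, in particular in dimensions $4$, $5$ and $6$. Our flows are not suspensions, so they do not bear on the conjecture that holomorphic Anosov \textit{diffeomorphisms} are algebraic (\cite{ghys, cantat}).

The construction combines two known techniques. The first is to lift a flow horizontally to a flat torus bundle with hyperbolic holonomy. It is due to Tomter (\cite{tomter}), and in the homogeneous case it produces hyperbolic nil-suspensions in the sense of Barbot and Maquera (\cite{BM}). Over general real Anosov flows, such lifts are studied in \cite{BBGR}. D. Zhang (\cite{zhang}) recently built examples over the flows of Fenley, Mann and Potrie (\cite{FMP}), using the action of an arithmetic Kleinian group on ${\rm M}_2(\CC)$ by left multiplication. This is the action that we deform.

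The second technique is bending along a totally geodesic surface (\cite{JM}), with the bending element chosen to be integral, as in the work of Ballas and Long (\cite{BL}). Our bending is of anti-de Sitter type (\cite{mess}). It is not linear for the usual complex structure of ${\rm M}_2(\CC)$, but it is linear for another one. Its hyperbolicity can be deduced from theorems of Barbot and M\'erigot (\cite{BMe, barbot}); we give a short direct proof. Since the bending parameter is unbounded, we can find closed geodesics along which one direction of the fiber is expanded very slowly. Theorems \ref{th:rough} and \ref{th:nonalg} both come from these geodesics. For real Anosov systems, arbitrarily low regularity is a known phenomenon (\cite{HW}).

\subsection*{Notations}
We put $G=\SL(2,\CC)$ and $a_T={\rm diag}(T,T^{-1})$. The hyperbolic space $\HH^3=G/{\rm SU}(2)$ has base point $o$ and boundary $\PP^1=\CC\cup\{\infty\}$. Geodesics are complete, oriented and have unit speed. Each of them is of the form
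$$c_g(\tau)=g\,a_{e^{\tau/2}}\,o\qquad(g\in G),$$
and $c_g$ goes from $g0$ to $g\infty$. A loxodromic element $\gamma$ has translation length $\ell(\gamma)$, attracting point $\gamma^+$ and repelling point $\gamma^-$. The letter $C$ denotes positive constants which may change from line to line.

\subsection*{Organization of the paper}
Section \ref{sec:preli} explains how a hyperbolic representation preserving a lattice and a complex structure yields a holomorphic Anosov flow. The manifolds $M_m$ are defined in section \ref{sec:examples}, and the three theorems are proved in section \ref{sec:proofs}. Section \ref{sec:conclusion} deals with other dimensions and with suspensions. The classical results that we use are stated in the appendix, section \ref{sec:appendix}.

\section{Preliminaries}
\label{sec:preli}

In this section $\Gamma$ is any torsion-free uniform lattice in $G$.

\subsection{Hyperbolic representations}
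\label{sub:hyp}

Let $\rho:\Gamma\to\GL(W)$ be a representation on a non-zero real vector space of finite dimension. Choose a continuous family $(\|\cdot\|_x)_{x\in\HH^3}$ of Euclidean norms on $W$ such that
$$\|\rho(\gamma)w\|_{\gamma x}=\|w\|_x .$$
By cocompactness, any two such families are uniformly equivalent. For the same reason, the norms $\|\cdot\|_x$ and $\|\cdot\|_y$ are uniformly equivalent as long as $d(x,y)$ stays bounded.

\begin{definition}
\label{def:hyp}
The representation $\rho$ is \textbf{hyperbolic} if there are a continuous map $\xi$ from $\PP^1$ to the Grassmannian of $W$ and constants $C,\kappa>0$ such that, for every geodesic $c$ from $z_-$ to $z_+$,
$$W=\xi(z_-)\oplus\xi(z_+),\qquad \|w\|_{c(\tau)}\leq Ce^{-\kappa\tau}\|w\|_{c(0)}\quad (w\in\xi(z_+),\ \tau\geq0).$$
\end{definition}

Assume that $\rho$ is hyperbolic. Reversing $c$, we see that the non-zero vectors of $\xi(z_-)$ grow exponentially along $c$. So $\xi(z)$ is exactly the set of vectors whose norm tends to $0$ along a ray ending at $z$, and $\xi$ is $\rho$-equivariant. The spaces $\xi(z)$ are pairwise supplementary, hence have dimension $\frac12\dim W$.

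Let $\gamma\neq1$, and let $x$ be on its axis. From $\|\rho(\gamma)^{-n}w\|_x=\|w\|_{\gamma^nx}$ we get, for the eigenvalues $\lambda$ of $\rho(\gamma)$,
\begin{equation}
\label{eq:eigen}
|\lambda|\geq e^{\kappa\ell(\gamma)}\ \text{ on }\xi(\gamma^+),\qquad |\lambda|\leq e^{-\kappa\ell(\gamma)}\ \text{ on }\xi(\gamma^-).
\end{equation}

\begin{lemma}
\label{le:criterion}
Assume that, for every geodesic $c$ and every $w\neq0$, the function $\tau\mapsto\|w\|_{c(\tau)}$ is unbounded on $\RR$. Then $\rho$ is hyperbolic.
\end{lemma}

\begin{proof}
The formula $(g,w)\mapsto(ga_{e^{\tau/2}},w)$ defines a linear flow on the vector bundle $\Gamma\backslash(G\times W)$ over $\Gamma\backslash G$. By hypothesis it has no non-zero bounded orbit. The base flow preserves a finite measure of full support, so it is chain recurrent. Theorem~\ref{th:selgrade} gives a continuous splitting $W=W^s_g\oplus W^u_g$, with uniform exponential contraction of $W^s_g$ in the future and of $W^u_g$ in the past.

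The space $W^s_g$ consists of the vectors whose norm tends to $0$ along $c_g$ as $\tau\to+\infty$. Two rays with the same endpoint stay at bounded distance, so $W^s_g$ depends only on $g\infty$; call it $\xi(g\infty)$. Reversing $c_g$ gives $W^u_g=\xi(g0)$.
\end{proof}

\subsection{Flat torus bundles}
\label{sub:bundles}

Let $V$ be a non-zero complex vector space, $\Lambda$ a lattice in $V$, and $\rho:\Gamma\to\GL_\CC(V)$ a representation preserving $\Lambda$. The group $\Lambda\rtimes_\rho\Gamma$ acts on $G\times V$ by
$$(\delta,\gamma)\cdot(g,v)=(\gamma g,\rho(\gamma)v+\delta).$$
This action is holomorphic, free, properly discontinuous and cocompact. The quotient $M(\rho,\Lambda)$ is a compact complex manifold, fibered over $\Gamma\backslash G$ with fiber $V/\Lambda$. Since $G\times V$ is simply connected, its fundamental group is $\Lambda\rtimes_\rho\Gamma$. It carries the locally free holomorphic action
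$$\phi_T(g,v)=(ga_T,v).$$
Using left invariant vector fields, we identify each tangent space of $G\times V$ with $\mathfrak{sl}(2,\CC)\oplus V$. Let $E_{12}$ and $E_{21}$ be the off-diagonal elementary matrices.

\begin{proposition}
\label{pro:anosov}
If $\rho$ is hyperbolic, then $\phi$ is a holomorphic Anosov flow, with
\begin{equation}
\label{eq:bundles}
E^{ss}_{(g,v)}=\CC E_{12}\oplus\xi(g\infty),\qquad E^{uu}_{(g,v)}=\CC E_{21}\oplus\xi(g0).
\end{equation}
If moreover $\det_\CC\rho=1$, then $\phi$ preserves a holomorphic volume form.
\end{proposition}

\begin{proof}
At the point $(g,v)$, use a fixed norm on $\mathfrak{sl}(2,\CC)$ and the norm $\|\cdot\|_{go}$ on $V$. This defines a metric on $M(\rho,\Lambda)$. The differential of $\phi_T$ is ${\rm Ad}(a_T^{-1})\oplus{\rm id}_V$. It multiplies $E_{12}$ by $T^{-2}$ and $E_{21}$ by $T^2$, and it fixes the diagonal matrices, which span $T\cO$. The spaces \eqref{eq:bundles} are invariant because $a_T$ fixes $0$ and $\infty$. Since $ga_To=c_g(2\log|T|)$, the estimates in the fiber direction are those of Definition~\ref{def:hyp}. For the volume form, take the product of a bi-invariant holomorphic $3$-form on $G$ and a constant volume form on $V$.
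\end{proof}

\section{Examples}
\label{sec:examples}

\subsection{An arithmetic lattice}
\label{sub:arith}

The matrices
$$I=\begin{pmatrix}\sqrt2&0\\0&-\sqrt2\end{pmatrix},\qquad J=\begin{pmatrix}0&\sqrt5\\ \sqrt5&0\end{pmatrix}$$
satisfy $I^2=2$, $J^2=5$ and $IJ=-JI$. So $\cR=\ZZ+\ZZ I+\ZZ J+\ZZ IJ$ is a subring and a lattice of ${\rm M}_2(\RR)$, and $\cR+i\cR$ is an order in a quaternion algebra over $\QQ(i)$. The norm form of this algebra is
$$(x_0^2-2x_1^2)-5(x_2^2-2x_3^2).$$
It has no non-trivial zero over $\QQ_5$, because $2$ is not a square modulo $5$. As $\QQ(i)$ embeds in $\QQ_5$, the algebra is a division algebra. Therefore
$$\Gamma_0=G\cap(\cR+i\cR)$$
is a uniform lattice in $G$ (\cite[Theorem 8.1.2]{MR}).

Let $H\subset\HH^3$ be the plane bounded by $\RR\cup\{\infty\}$. Its \textit{positive side} is the one bounded by the upper half plane. The next lemma is a classical argument of Millson (\cite{millson}).

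\begin{lemma}
\label{le:surface}
There is a torsion-free subgroup $\Gamma$ of finite index in $\Gamma_0$ such that the stabilizer of $H$ in $\Gamma$ is $\Delta=\Gamma\cap\SL(2,\RR)$, and $\Delta\backslash H$ is a closed, embedded, non-separating surface in $\Gamma\backslash\HH^3$.
\end{lemma}

\begin{proof}
Let $\Gamma_1\subset\Gamma_0$ be a torsion-free subgroup of finite index, invariant under complex conjugation. Let $\sigma$ be the reflection in $H$, so that $\sigma\gamma\sigma=\bar\gamma$ as isometries. If $\gamma\in\Gamma_1$ and $x\in H\cap\gamma H$, then $\gamma\bar\gamma^{-1}\in\Gamma_1$ fixes $x$. So $\gamma$ belongs to $\Delta_1=\Gamma_1\cap\SL(2,\RR)$. Hence $\Sigma=\Delta_1\backslash H$ embeds in $\Gamma_1\backslash\HH^3$. It is closed, being a component of the fixed set of the involution induced by $\sigma$. If $\Sigma$ does not separate, take $\Gamma=\Gamma_1$.

Otherwise $\Gamma_1=A_1*_{\Delta_1}A_2$. Each side of $\Sigma$ is aspherical and $\Sigma$ is null-homologous in it, so $A_j\neq\Delta_1$. Thus each $A_j$ contains a non-real matrix. Reduce modulo a large integer in the ring $\cR+i\cR$. The image of $\Delta_1$ is then a proper subgroup of the image of each $A_j$. Let $\Gamma\subset\Gamma_1$ be the kernel of this reduction. The graph dual to the preimage of $\Sigma$ in $\Gamma\backslash\HH^3$ is finite and has no vertex of valence less than two, so it contains a cycle. The deck group is transitive on its edges. Hence no component of the preimage separates.
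\end{proof}

We fix this lattice $\Gamma$. The translates of $H$ by $\Gamma$ are called \textit{walls}, and the components of their complement \textit{chambers}. Each wall inherits a positive side from $H$, since $\Delta$ preserves both sides of $H$. By Lemma~\ref{le:surface}, distinct walls are at distance at least some $d_0>0$, and $\Gamma$ is transitive on chambers. The graph dual to the walls is a tree. Let $\Omega_0$ be the chamber adjacent to $H$ on its positive side.

\subsection{Bending}
\label{sub:bending}

From now on $W$ is $\CC^2$, regarded as a real vector space of dimension four. For $t\in\RR$, define $u^t\in\GL(W)$ by
$$u^t(a+ib)=e^ta+ie^{-t}b\qquad(a,b\in\RR^2).$$
It commutes with $\SL(2,\RR)$. Both $u^t$ and $G$ preserve the symplectic form
$$\omega(a+ib,a'+ib')=\im\det(a+ib,a'+ib')=\det(a,b')+\det(b,a').$$
For a wall $Y=\gamma H$, the map $u_Y^t=\gamma u^t\gamma^{-1}$ does not depend on the choice of $\gamma$.

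Fix $t>0$. Given a chamber $\Omega$, join $\Omega_0$ to $\Omega$ by a path crossing the walls $Y_1,\dots,Y_k$ in this order. Put $\epsilon_j=1$ if the path crosses $Y_j$ towards its positive side, and $\epsilon_j=-1$ otherwise. The product
$$\beta_\Omega=u_{Y_k}^{\epsilon_kt}\cdots u_{Y_1}^{\epsilon_1t}$$
does not depend on the path, because the dual graph is a tree. A path through $\gamma\Omega_0$ gives $\beta_{\gamma\Omega}=(\gamma\beta_\Omega\gamma^{-1})\beta_{\gamma\Omega_0}$. So the maps $\rho_t(\gamma)=\beta_{\gamma\Omega_0}^{-1}\gamma$ satisfy
\begin{equation}
\label{eq:equiv}
\beta_{\gamma\Omega}\,\rho_t(\gamma)=\gamma\,\beta_\Omega
\end{equation}
for every chamber $\Omega$. It follows that $\rho_t:\Gamma\to{\rm Sp}(W,\omega)$ is a representation.

Let $s\in\Gamma$ map $\Omega_0$ to the other chamber adjacent to $H$. By construction,
\begin{equation}
\label{eq:hs}
\rho_t(s)=u^ts,\qquad \rho_t(h)=h\quad(h\in\Delta).
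\end{equation}

\subsection{The manifolds $M_m$}
\label{sub:manifolds}

Regard $V={\rm M}_2(\CC)$ as the space $W\oplus W$ of pairs of columns, and let $\GL(W)$ act diagonally. We equip $V$ with the complex structure
$$\cJ(w_1,w_2)=(-w_2,w_1),$$
which is \textit{not} multiplication by $i$. Then $(V,\cJ)$ is the complexification of the real vector space $W$. So every element of ${\rm Sp}(W,\omega)$ acts on $V$ as a $\cJ$-linear map of complex determinant $1$.

We now choose the lattice. The matrix $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ preserves $\ZZ[i]\subset\CC=\RR^2$. It is symmetric, with eigenvalues $\mu^{\pm1}$, where $\mu=(3+\sqrt5)/2$. Diagonalizing it by a rotation, we find a complex number $\zeta$ of modulus one such that $\zeta\ZZ[i]$ is preserved by $x+iy\mapsto\mu x+i\mu^{-1}y$. Put
$$\Lambda=\zeta(\cR+i\cR)=\cR\otimes_\ZZ\zeta\ZZ[i]\ \subset\ {\rm M}_2(\RR)\otimes_\RR\CC=V.$$
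The first expression shows that this lattice is preserved by $\Gamma$, and the second that it is preserved by $u^{\log\mu}$. If $t=m\log\mu$ with $m$ an integer, each $\rho_t(\gamma)$ is a product of elements of $\Gamma$ and powers of $u^{\log\mu}$, so it preserves $\Lambda$.

\begin{definition}
For $m\geq1$, we put $M_m=M(\rho_t\oplus\rho_t,\Lambda)$, where $t=m\log\mu$ and $V$ has the complex structure $\cJ$.
\end{definition}

This compact complex manifold has dimension $3+4=7$.

\section{Dynamics and topology of the examples}
\label{sec:proofs}

\subsection{The Anosov property}
\label{sub:anosov}

\begin{theorem}
\label{th:flow}
For every $m\geq1$, the diagonal flow lifts to a holomorphic Anosov flow on $M_m$ which preserves a holomorphic volume form.
\end{theorem}

By Proposition~\ref{pro:anosov}, it suffices to show that $\rho_t$ is hyperbolic for every $t>0$. We use a monotone quadratic form, a device which goes back to Lewowicz (\cite{lewowicz}).

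For $x=go$, let $|w|_x=|g^{-1}w|$ be the standard Hermitian norm on $\CC^2$ at $x$. By \eqref{eq:equiv}, $|\beta_{\gamma\Omega}\rho_t(\gamma)w|_{\gamma x}=|\beta_\Omega w|_x$. Since $\Gamma$ is cocompact and the chambers are locally finite, there is a constant $C$, depending on $t$, such that
\begin{equation}
\label{eq:compare}
C^{-1}\|w\|_x\leq|\beta_\Omega w|_x\leq C\|w\|_x\qquad(x\in\overline\Omega).
\end{equation}

Let $c=c_g$ be a geodesic, and write $g^{-1}w=(p,q)\in\CC^2$. Then
\begin{equation}
\label{eq:norm}
|w|_{c(\tau)}^2=e^{-\tau}|p|^2+e^\tau|q|^2 .
\end{equation}
Define
$$P_c(w)=pq,\qquad Q_c(w)=\im P_c(w).$$
These forms do not change when $g$ is replaced by $ga_T$, so they depend only on the endpoints of $c$. They change sign when $c$ is reversed, and $P_{\gamma c}(\gamma w)=P_c(w)$. By \eqref{eq:norm},
\begin{equation}
\label{eq:small}
|Q_c(w)|\leq e^{-(\tau'-\tau)/2}\,|w|_{c(\tau)}\,|w|_{c(\tau')}\qquad(\tau\leq\tau').
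\end{equation}

\begin{lemma}
\label{le:jump}
Assume that $c$ crosses the wall $Y$ transversely, with sign $\epsilon$. Then, for $t>0$, the quadratic form $w\mapsto Q_c(u_Y^{\epsilon t}w)-Q_c(w)$ is positive definite.
\end{lemma}

\begin{proof}
By equivariance we may assume $Y=H$. We first show that $\epsilon Q_c$ is positive definite on $\RR^2$. Reversing $c$ if necessary, assume $\epsilon=1$. The endpoints of $c$ then satisfy $\im z_-<0<\im z_+$, and
$$P_c(x,y)=-\frac{(x-z_-y)(x-z_+y)}{z_+-z_-}.$$
For real $x$, the numbers
$$\frac1{P_c(x,1)}=\frac1{x-z_-}-\frac1{x-z_+}\qquad\text{and}\qquad\frac1{P_c(1,0)}=z_--z_+$$
have negative imaginary part. Hence $Q_c>0$ on $\RR^2\setminus\{0\}$.

Now let $w=a+ib$. Since $P_c$ is a complex quadratic form, $P_c(w)$ is the sum of $P_c(a)-P_c(b)$ and of a term bilinear in $(a,b)$. The latter is unchanged by $u^{\epsilon t}$. Therefore
$$Q_c(u^{\epsilon t}w)-Q_c(w)=(e^{2\epsilon t}-1)\,Q_c(a)+(1-e^{-2\epsilon t})\,Q_c(b).$$
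Both coefficients have the sign of $\epsilon$, and the lemma follows.
\end{proof}

\begin{proposition}
\label{pro:hyp}
For every $t>0$, the representation $\rho_t$ is hyperbolic.
\end{proposition}

\begin{proof}
We apply Lemma~\ref{le:criterion}. Assume that a vector $w\neq0$ has bounded norm along a geodesic $c$. By \eqref{eq:compare} and \eqref{eq:norm}, $c$ is not contained in the closure of a chamber. So it lies in no wall, and it crosses walls transversely at a non-empty discrete set of times.

When $c(\tau)$ lies in the chamber $\Omega$, put
$$w(\tau)=\beta_\Omega w,\qquad f(\tau)=Q_c(w(\tau)).$$
By \eqref{eq:compare}, $|w(\tau)|_{c(\tau)}$ is bounded, and so is $f$ by \eqref{eq:small}. The function $f$ is constant between crossings. When $c$ crosses $Y$ with sign $\epsilon$, the vector $w(\tau)$ is multiplied by $u_Y^{\epsilon t}$, so $f$ makes a positive jump by Lemma~\ref{le:jump}. Thus $f$ has finite limits at $\pm\infty$, and $f(-\infty)<f(+\infty)$. We get a contradiction by showing that both limits vanish.

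Consider one end of $c$. There are two cases.

-- \textit{There are arbitrarily long intervals without crossing, arbitrarily far towards this end.} On such an interval $w(\tau)$ is constant. By \eqref{eq:small}, $f$ takes arbitrarily small values on these intervals. So its limit is $0$.

-- \textit{Towards this end, there are infinitely many crossings, and consecutive ones are at most some time $D$ apart.} Suppose that $c$ crosses $Y$ at an angle $\theta$. Within time $D$ it reaches another wall, at distance at least $d_0$ from $Y$. So $\sin\theta\geq\sinh d_0/\sinh D$. The unit vectors based on a wall and satisfying this inequality form a compact set modulo $\Gamma$. The positive definite form of Lemma~\ref{le:jump} depends continuously and equivariantly on such a vector. Hence there is $\eta>0$ such that the jump of $f$ at each of these crossing times $\tau$ is at least
$$\eta\,|w(\tau^-)|^2_{c(\tau)}\geq\eta\,|f(\tau^-)|.$$
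The jumps tend to $0$, since $f$ is monotone and bounded. So the limit of $f$ is again $0$.
\end{proof}

This completes the proof of Theorem~\ref{th:flow}. We write $\xi_t$ for the map associated with $\rho_t$ by Definition~\ref{def:hyp}. The map associated with $\rho_t\oplus\rho_t$ is $\xi_t\oplus\xi_t$.

\begin{remark}
\label{rk:lagrangian}
The planes $\xi_t(z)$ are Lagrangian. Indeed, $\omega$ is invariant, so $|\omega(w,w')|\leq C\|w\|_x\|w'\|_x$ for all $x\in\HH^3$. For $w,w'\in\xi_t(z)$, let $x$ tend to $z$ along a ray.
\end{remark}

\subsection{Slowly expanded directions}
\label{sub:slow}

For $\gamma\neq1$, the symplectic map $\rho_t(\gamma)$ has no eigenvalue of modulus one, by \eqref{eq:eigen}. We denote the moduli of its eigenvalues by
$$\lambda_1\geq\lambda_2>1>\lambda_2^{-1}\geq\lambda_1^{-1}.$$

\begin{lemma}
\label{le:slow}
There is a constant $C$, independent of $t$, with the following property. For every large $t$ there is an element $\gamma_t\in\Gamma$ such that $\ell(\gamma_t)\geq2t-C$, and such that $\rho_t(\gamma_t)$ satisfies $\lambda_2\leq C<\lambda_1$.
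\end{lemma}

\begin{proof}
Write the element $s$ of \eqref{eq:hs} as $s_1+is_2$, with $s_1$ and $s_2$ real. We have $s_1\neq0$, since otherwise $s$ would preserve $H$ without being real. The non-trivial elements of the cocompact Fuchsian group $\Delta$ are hyperbolic and span ${\rm M}_2(\RR)$. So one of them, $h$, satisfies $\tr(hs_1)\neq0$.

Write $h=\nu\pi+\nu^{-1}\pi'$, where $\nu$ is real, $|\nu|>1$, and $\pi$, $\pi'$ are the spectral projections. Replacing $h$ by $h^{-1}$ if necessary, we may assume $\tr(\pi s_1)\neq0$. Then $|\tr(h^ns_1)|\geq C^{-1}|\nu|^n$ for large $n$.

Let $n$ be the integer such that $|\nu|^n\leq e^t<|\nu|^{n+1}$, and put $\gamma_t=h^ns$. For large $t$,
$$2e^{\ell(\gamma_t)/2}\geq|\re\tr\gamma_t|=|\tr(h^ns_1)|\geq C^{-1}e^t .$$
This gives the estimate on $\ell(\gamma_t)$.

By \eqref{eq:hs}, $\rho_t(\gamma_t)=h^nu^ts$. In a basis of $W$ which does not depend on $t$, the map $h^nu^t$ is diagonal, with entries of moduli
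$$|\nu|^ne^t\geq|\nu|^{-n}e^t\geq|\nu|^ne^{-t}\geq|\nu|^{-n}e^{-t}.$$
So the norm of $\rho_t(\gamma_t)$ on $\bigwedge^2W$ is at most $Ce^{2t}$, and $\lambda_1\lambda_2\leq Ce^{2t}$. On the other hand, in the decomposition $W=\RR^2\oplus i\RR^2$,
$$\rho_t(\gamma_t)=\begin{pmatrix}e^th^ns_1&-e^th^ns_2\\ e^{-t}h^ns_2&e^{-t}h^ns_1\end{pmatrix}.$$
Taking the trace, $4\lambda_1\geq(e^t+e^{-t})|\tr(h^ns_1)|\geq C^{-1}e^{2t}$. Hence $\lambda_2$ stays bounded, while $\lambda_1$ tends to infinity.
\end{proof}

\subsection{Regularity of the distributions}
\label{sub:rough}

\begin{theorem}
\label{th:rough}
Let $\alpha>0$. For $m$ large enough, none of the distributions $E^{ss}$, $E^{uu}$, $E^s$, $E^u$ is $\alpha$-H\"older on any non-empty open subset of $M_m$.
\end{theorem}

\begin{proof}
By \eqref{eq:bundles}, each of these distributions is, in our trivialization, the sum of a constant subspace of $\mathfrak{sl}(2,\CC)$ and of two copies of $\xi_t(g\infty)$ or of $\xi_t(g0)$. The maps $g\mapsto g\infty$ and $g\mapsto g0$ are submersions. So it suffices to show that, for large $t$, the map $\xi_t$ is not $\alpha$-H\"older on any non-empty open subset of $\PP^1$. As $\xi_t$ is equivariant and the $\Gamma$-orbits in $\PP^1$ are dense, we only have to find one point near which it is not $\alpha$-H\"older.

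Let $\gamma=\gamma_t$ be given by Lemma~\ref{le:slow}. For large $t$,
\begin{equation}
\label{eq:rates}
\alpha\,\ell(\gamma)>2\log\lambda_2 .
\end{equation}
Choose a coordinate on $\PP^1$ in which $\gamma^+=0$ and $\gamma^-=\infty$. Then $\gamma z=kz$, with $|k|=e^{-\ell(\gamma)}$. For $z\in\CC$, the plane $\xi_t(z)$ is the graph of a linear map $F_z:\xi_t(0)\to\xi_t(\infty)$. Define a bilinear form on $\xi_t(0)$ by
$$B_z(w,w')=\omega(w,F_zw').$$
It depends continuously on $z$, and $B_0=0$. It is symmetric by Remark~\ref{rk:lagrangian}. For $z\neq z'$, the planes $\xi_t(z)$ and $\xi_t(z')$ are transverse, so $B_z-B_{z'}$ is non-degenerate. Finally, equivariance gives
$$B_{kz}(\rho_t(\gamma)w,\rho_t(\gamma)w')=B_z(w,w').$$

Since $\lambda_1>\lambda_2$, the plane $\xi_t(0)$ has a basis $(e_1,e_2)$ of eigenvectors of $\rho_t(\gamma)$, with real eigenvalues $\pm\lambda_1$ and $\pm\lambda_2$. The function $\psi(z)=B_z(e_2,e_2)$ satisfies
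$$\psi(kz)=\lambda_2^{-2}\psi(z).$$
We claim that $\psi$ is not identically zero. Otherwise, for $z\neq z'$,
$$0\neq\det(B_z-B_{z'})=-\bigl(B_z(e_1,e_2)-B_{z'}(e_1,e_2)\bigr)^2,$$
and $z\mapsto B_z(e_1,e_2)$ would be a continuous injection of $\CC$ into $\RR$, which is impossible.

Choose $z$ with $\psi(z)\neq0$. By \eqref{eq:rates}, $|\psi(k^jz)|/|k^jz|^\alpha$ tends to infinity with $j$. Hence $\xi_t$ is not $\alpha$-H\"older near $\gamma^+$.
\end{proof}

\subsection{The fundamental group}
\label{sub:group}

\begin{theorem}
\label{th:nonalg}
For $m$ large enough, no finite index subgroup of $\pi_1(M_m)$ is isomorphic to a uniform lattice in a connected Lie group. Hence no finite cover of $M_m$ is homotopy equivalent to a double coset space, and the flow is not orbit equivalent to an algebraic action, even up to finite covers. The groups $\pi_1(M_m)$ fall into infinitely many commensurability classes.
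\end{theorem}

The obstruction is an integrality property of the expansion rates.

\begin{proposition}
\label{pro:weights}
Let $\rho:\Gamma\to\GL(V)$ be a hyperbolic representation preserving a lattice $\Lambda$. Assume that a finite index subgroup of $\Lambda\rtimes_\rho\Gamma$ is a uniform lattice in a connected Lie group $L$. Then, for every $\gamma\neq1$, every eigenvalue $\lambda$ of $\rho(\gamma)$ satisfies
$$\log|\lambda|\in\tfrac12\,\ell(\gamma)\,\ZZ .$$
\end{proposition}

\begin{proof}
It is enough to prove the conclusion for a power of $\gamma$. Replacing $\Gamma$ by a finite index subgroup and $\Lambda$ by a multiple, we may thus assume that $\Pi=\Lambda\rtimes_\rho\Gamma$ is itself a uniform lattice in $L$. Since $\Pi$ is torsion-free, we may divide $L$ by its largest compact connected normal subgroup, and assume that this subgroup is trivial. The nilradical $N$ of $L$ is then simply connected. We use the notations $R$, $S_c$ and $A=RS_c$ of \S~\ref{sub:lattices}.

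By \eqref{eq:eigen}, $\rho(\gamma)-1$ is invertible for $\gamma\neq1$. So $\rho$ is faithful, and $[\Gamma,\Lambda']$ has finite index in $\Lambda$ whenever $\Lambda'$ has. Recall also that $\Gamma$ has no non-trivial amenable normal subgroup.

\medskip
\noindent\textit{Step 1: $\Pi\cap N$ is a finite index subgroup of $\Lambda$.} This group is nilpotent and normal in $\Pi$, hence contained in $\Lambda$. By Theorem~\ref{th:heredity}, the images of $\Pi$ in $L/A$ and $L/N$ are lattices. The image of $\Lambda$ in $L/A$ is an abelian normal subgroup of the first of these, so it is central by Theorem~\ref{th:semisimple}. Therefore $\Lambda_1=[\Gamma,\Lambda]$ lies in $A$.

Since $[L,R]\subset N$, the image of $S_c$ in $L/N$ is a compact normal subgroup containing the image of $[L,A]$. So $[\Gamma,\Lambda_1]$ has finite image in $L/N$. As $[\Gamma,\Lambda_1]$ has finite index in $\Lambda$, the claim follows.

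\medskip
\noindent\textit{Step 2: $\rho(\Gamma)$ is a uniform lattice in a closed connected subgroup $L'$ of $\GL(V)$.} By Theorem~\ref{th:heredity}, the abelian group $\Pi\cap N$ is a lattice in the simply connected nilpotent group $N$. So $N$ is a vector group, which Step 1 identifies with $V$. Let $L'\subset\GL(V)$ be the image of $L$ acting on $N$ by conjugation. The image of $\Pi$ is $\rho(\Gamma)$, which is discrete because it preserves $\Lambda$. Thus $L'$ is the product of $\rho(\Gamma)$ and a compact set. In particular it is closed.

\medskip
\noindent\textit{Step 3: conclusion.} Let $A'\subset L'$ be the analogue of $A$. The group $\rho(\Gamma)\cap A'$ is amenable and normal in $\rho(\Gamma)\simeq\Gamma$, hence trivial. By Theorem~\ref{th:heredity}, $A'$ is compact and $\Gamma$ embeds as a uniform lattice in $L'/A'$. By Theorem~\ref{th:semisimple}, the center of $L'/A'$ is finite. Its preimage $K'$ in $L'$ is therefore compact. By Mostow rigidity, we can identify $L'/K'$ with $\PSL(2,\CC)$ so that $\rho(\gamma)$ projects to the class of $\gamma$.

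Since $G$ is simple and simply connected, its projection to $L'/K'$ lifts to a homomorphism $\varrho:G\to L'$. The identity component of ${\rm Aut}(K')$ is compact, so $\varrho(G)$ commutes with $K'$. Hence $\rho(\gamma)$ is the product of $\varrho(\gamma)$ and an element of $K'$ commuting with it. The eigenvalues of $\rho(\gamma)$ and of $\varrho(\gamma)$ thus have the same moduli. Finally, $\gamma$ is conjugate to some $a_T$ with $|T|=e^{\ell(\gamma)/2}$. In a finite dimensional representation of $G$, the moduli of the eigenvalues of $a_T$ are integer powers of $|T|$.
\end{proof}

\noindent\textit{Proof of Theorem~\ref{th:nonalg}.}
For large $t$, the element $\gamma_t$ of Lemma~\ref{le:slow} satisfies
$$0<\log\lambda_2<\tfrac12\ell(\gamma_t).$$
The first assertion follows from Proposition~\ref{pro:weights}, and the second from Lemma~\ref{le:pi1}.

For the last one, let $\delta_m$ be the infimum of $\bigl|\log|\lambda|\bigr|/\ell(\gamma)$, over all $\gamma\neq1$ and all eigenvalues $\lambda$ of $\rho_t(\gamma)$, with $t=m\log\mu$. It does not change if $\gamma$ is restricted to a finite index subgroup. An isomorphism between finite index subgroups of $\pi_1(M_m)$ and $\pi_1(M_{m'})$ matches their intersections with $\Lambda$, since these are their largest abelian normal subgroups. It therefore conjugates the two representations on $V$, up to an isomorphism between finite index subgroups of $\Gamma$. The latter preserves translation lengths, by Mostow rigidity. So $\delta_m$ depends only on the commensurability class of $\pi_1(M_m)$. But $\delta_m>0$ by \eqref{eq:eigen}, and $\delta_m\to0$ by Lemma~\ref{le:slow}.\qed

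\section{Conclusion}
\label{sec:conclusion}

\subsection{Other dimensions}
\label{sub:dimensions}

Replacing $V$ and $\Lambda$ by $V^r$ and $\Lambda^r$ changes neither the regularity of $\xi$ nor the set of eigenvalues. Theorems \ref{th:flow}, \ref{th:rough} and \ref{th:nonalg} therefore hold in dimension $4r+3$ for every $r\geq1$. Examples of dimension less than seven would need a different construction:

\begin{proposition}
In the setting of \S~\ref{sub:bundles}, assume that $\rho$ is hyperbolic. Then the complex dimension of $M(\rho,\Lambda)$ is odd and at least $7$.
\end{proposition}

\begin{proof}
The norms $\|\cdot\|_x$ can be chosen Hermitian. So the spaces $\xi(z)$ are complex subspaces, of half the dimension of $V$, and $\dim_\CC V$ is even. Assume that it equals $2$. Then $\xi:\PP^1\to\PP(V)$ is a continuous injection between two-spheres, hence is onto. So some non-zero vector of $\Lambda$ lies in some $\xi(z)$, and its norm tends to $0$ along a ray. But, by cocompactness, $\|\delta\|_x$ has a positive lower bound for $x\in\HH^3$ and $\delta\in\Lambda\setminus\{0\}$.
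\end{proof}

\subsection{Suspensions and diffeomorphisms}

If a holomorphic Anosov flow is a suspension, there is a map to a circle $\RR/b\ZZ$ which sends $\phi_T$ to the translation by $\log|T|$. The induced homomorphism $\pi_1(M)\to\RR$ is positive on every loop
$$\tau\mapsto\phi_{\exp(\tau\theta)}(x),\qquad 0\leq\tau\leq1,\quad\re\theta>0 .$$
In $M_m$, an element $\gamma=ga_Tg^{-1}$ of $\Gamma$ with $|T|>1$ is freely homotopic to such a loop through $(g,0)$. This applies both to $\gamma$ and to $\gamma^{-1}$, for any $\gamma\neq1$. Hence our flows are not suspensions.

For $|T|>1$, the map $\phi_T$ is a partially hyperbolic biholomorphism of $M_m$, with isometric center of complex dimension one. By Theorem~\ref{th:rough}, a single neutral complex direction is thus enough to make the stable and unstable distributions of a biholomorphism arbitrarily irregular.

\section{Appendix}
\label{sec:appendix}

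\subsection{Linear flows without bounded orbits}

\begin{theorem}[Selgrade \cite{selgrade}, Sacker--Sell \cite{SS}]
\label{th:selgrade}
Consider a continuous linear flow on a vector bundle of finite rank over a compact metric space. Assume that the base flow is chain recurrent, and that no non-zero vector has a bounded orbit. Then the bundle is the direct sum of two continuous invariant subbundles. The first is uniformly exponentially contracted in the future, and the second in the past.
\end{theorem}

\subsection{Lattices in Lie groups}
\label{sub:lattices}

Let $L$ be a connected Lie group, $R$ its radical and $N$ its nilradical. Let $S_c$ be the product of the compact simple factors of a Levi subgroup. Then $A=RS_c$ is a closed amenable normal subgroup, and $L/A$ is semisimple without compact factors.

\begin{theorem}[Auslander, Mostow, Wang; see \cite{geng}]
\label{th:heredity}
Let $\Pi$ be a uniform lattice in $L$. Then $\Pi\cap A$ is a uniform lattice in $A$, and $\Pi$ projects to a uniform lattice in $L/A$. If $L$ has no non-trivial compact connected normal subgroup, the same holds with $N$ in place of $A$.
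\end{theorem}

\begin{theorem}[Borel, Mostow; see \cite{raghunathan, mostow}]
\label{th:semisimple}
Let $\Pi$ be a uniform lattice in a connected semisimple Lie group $S$ without compact factors, and let $Z$ be the center of $S$. Then:

-- every abelian normal subgroup of $\Pi$ lies in $Z$, and $\Pi\cap Z$ has finite index in $Z$;

-- if $Z$ is trivial, every isomorphism from $\Pi$ to a uniform lattice of $\PSL(2,\CC)$ extends to an isomorphism of real Lie groups $S\to\PSL(2,\CC)$.
\end{theorem}

\begin{lemma}
\label{le:pi1}
Let $K$ be a compact subgroup of $L$, and $\Pi$ a uniform lattice acting freely on $L/K$. Then a finite index subgroup of $\pi_1(\Pi\backslash L/K)$ is a uniform lattice in a connected Lie group.
\end{lemma}

\begin{proof}
After passing to a finite cover, we may assume that $K$ is connected. Let $\hat L$ be the covering group of $L$ associated with the image of $\pi_1(K)$ in $\pi_1(L)$. Then $K$ lifts isomorphically to a subgroup $\hat K$, and $\hat L/\hat K$ is the universal cover of $L/K$. The preimage of $\Pi$ in $\hat L$ is a uniform lattice. It acts freely on $\hat L/\hat K$, with quotient $\Pi\backslash L/K$.
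\end{proof}

\end{document}
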